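\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\Var}{Var}

\title{Ballistic deposition is rough in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the surface width of ballistic deposition tends to infinity with time on a substrate of any dimension $d$. This was known for $d = 1$. The result covers all lattice models with a finite range sticking rule, as well as the off-lattice model of falling balls. We show that, from any initial surface, the height at time $t$ lies in a given unit interval with probability at most a negative power of $\log t$. We deduce that every stationary surface of the lattice models is rough. The proof raises a last passage time by inserting particles along a geodesic, and lowers the cost of this operation from one scale to the next.
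\end{abstract}

\maketitle

\section{Introduction}

{\it Ballistic deposition} is one of the oldest models of a growing surface, going back to Vold's simulations of sedimentation \cite{vold}. Particles fall vertically at random places over a $d$-dimensional substrate and stick where they first touch the deposit. The height grows linearly in time \cite{sep, pen}. The main quantity of interest is the {\it width} $W(t)$, the standard deviation of the height above a point at time $t$ when the initial surface is flat. Scaling theory \cite{fv, kpz} predicts $W(t) \approx t^{1/3}$ for $d = 1$, and simulations show power laws also for $d = 2, 3, 4$, see \cite{bs, af}. Whether roughness persists in high dimensions is part of the debate on the upper critical dimension of the Kardar--Parisi--Zhang class, see \cite[Sec.~7.11]{wiese}.

Rigorous results are far behind these predictions. Penrose \cite{pen} proved that $W(t)^2 \ge c \log t$ for $d = 1$, both on the lattice and in the continuum. For $d \ge 2$ he obtained $W(t) \ge c$, and to our knowledge it has remained open whether $W(t)$ is unbounded, even in the physical case $d = 2$. See \cite{py} for limit theorems at a fixed time; \cite{ch1} for the existence of stationary surfaces; \cite{sud} for a linear bound on the variance; and \cite{ch2, grsz} for fluctuations in variants of the model.

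Penrose's proof adapts an argument of Pemantle and Peres \cite{pp} for first passage percolation. Like the related arguments in \cite{np, ch3}, it gives divergence only when space-time is a plane. In this paper we develop an argument which works in all dimensions.

\vspace{0.5em}

Our results are as follows.

\subsection{Divergence of the width} We consider the two families of models from \cite{pen}: lattice deposition with any finite range sticking rule, and deposition of balls with bounded, possibly random, radii (see Sec.~\ref{sec:prelim}). Let $h_t(x)$ be the height above $x$ at time $t$, and put
$$
\alpha := \frac{1}{48d + 66}.
$$

\begin{theorem}[Roughness in time, cf. Theorem~\ref{time} and Corollary~\ref{width}]\label{one}
For each of these models and every $d \ge 1$ there is a constant $C$ such that, for every initial surface, every point $x$ and all $t \ge 2$,
$$
\sup_{a \in \R}\, \Prob\left(a \le h_t(x) \le a + 1\right) \le C (\log t)^{-\alpha}.
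$$
In particular, $W(t) \ge c (\log t)^{\alpha}$ for some $c > 0$ and all large $t$.
\end{theorem}

Thus the heights are not tight under any centering. We do not obtain the predicted power law, see Sec.~\ref{sec:final}.

\subsection{Stationary surfaces} Since Theorem~\ref{one} is uniform in the initial surface, it also controls height differences.

\begin{theorem}[Roughness in space, cf. Theorem~\ref{space}]
For every real-valued initial surface, all $t \ge 2$ and all points $x, y$ with $|x - y| \ge 2$, we have
$$
\sup_{a \in \R}\, \Prob\left(a \le h_t(x) - h_t(y) \le a + 1\right) \le C \left(\log \min(t, |x - y|)\right)^{-\alpha}.
$$
\end{theorem}

It follows that every stationary law of a lattice model, including those constructed in \cite{ch1}, is rough (Corollary~\ref{stat}). It also follows that the saturated width on a torus diverges with the size of the torus (Corollary~\ref{torus}).

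\subsection{Lifting last passage times} The height is a last passage time: it is the largest weight of a chain of particles. We look for a random way of inserting particles which raises this weight and multiplies probabilities by at most $e^{\lambda}$. If the {\it cost} $\lambda$ is small, then the height cannot be concentrated (Sec.~\ref{sec:lifts}). We only use insertions, called {\it lifts}, from which no competitor gains more than the optimal chain does. In Sec.~\ref{sec:base} we construct lifts of bounded cost. In Sec.~\ref{sec:step} we show that cost $\lambda$ at time $\ell$ gives cost $(1 - \alpha)\lambda$ at time $\ell^2$. The dimension affects this step only through a polynomial bound on the number of particles within reach.

Several ingredients have precedents. Lower bounds on fluctuations through a cheap perturbation of the environment are the subject of \cite{ch3}. Modifications along a geodesic go back to van den Berg and Kesten \cite{bk}. Counting insertions against deletions of a pattern is the device behind Kesten's ratio theorem for self-avoiding walks \cite{kesten}. The series in Lemma~\ref{tilt} is a truncated form of Rubio de Francia's iteration from the theory of weights \cite{rdf}.

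\section{Preliminary definitions}\label{sec:prelim}

We write $|\cdot|$ for the Euclidean norm. Constants $c, C > 0$ depend only on the model and may change from line to line.

\subsection{Particles and surfaces} The {\it substrate} $S$ is $\Z^d$ or $\R^d$. A {\it profile} is a function $f : S \to [-\infty, \infty)$ which is bounded above on bounded sets. Its {\it support} is the set $\{f > -\infty\}$. Let $\delta_x$ be the profile equal to $0$ at $x$ and to $-\infty$ elsewhere. If $f$ or $g$ has bounded support, put
$$
\langle f, g \rangle := \sup_{z \in S}\, (f(z) + g(z)) \in [-\infty, \infty).
$$
We describe particles by two profiles, as for heaps of pieces \cite{gm}. There is a set $M$ of {\it types} with a measure $\nu$. A type $m$ has a {\it position} $y(m) \in S$, a {\it bottom} profile $\beta_m$ and a {\it top} profile $\tau_m$. Both profiles are supported within a fixed distance $R > 0$ of $y(m)$. A falling particle of type $m$ changes the surface $h$ by the rule
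\begin{align}\label{rule}
h \longmapsto \max\left(h,\ \langle h, \beta_m \rangle + \tau_m\right).
\end{align}
Put $w(m, m') := \langle \tau_m, \beta_{m'} \rangle$. Our models are the following.

\begin{definition}[Lattice models]
Let $D : \Z^d \to [-\infty, \infty)$ have finite support and $D(0) = 1$. Take $S = M = \Z^d$ with the counting measure, and
$$
y(x) = x, \qquad \beta_x(z) = D(x - z), \qquad \tau_x = \delta_x.
$$
An arrival at $x$ then replaces $h(x)$ by $\max_z (h(z) + D(x - z))$. In the standard {\it nearest neighbour model}, $D(z) = 0$ for $|z| = 1$ and $D(z) = -\infty$ for $|z| > 1$.
\end{definition}

\begin{definition}[Continuum models]
Let $F$ be a probability measure on $(0, R]$, possibly a point mass. Take $S = \R^d$, $M = \R^d \times (0, R]$ and $\nu = \mathrm{Leb} \otimes F$. The type $m = (y, \rho)$ is a ball of radius $\rho$ falling at $y(m) = y$:
$$
\beta_m(z) = \tau_m(z) = \sqrt{\rho^2 - |z - y|^2} \quad \text{ for } |z - y| < \rho,
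$$
and both profiles are $-\infty$ elsewhere. Here
\begin{align}\label{balls}
w(m, m') = \sqrt{(\rho + \rho')^2 - |y - y'|^2} \quad \text{ for } |y - y'| < \rho + \rho',
\end{align}
and $w(m, m') = -\infty$ otherwise.
\end{definition}

The support of $\tau_m$ is called the {\it footprint} of $m$. In both families, $w(m, m) > 0$, and $\beta_m + \tau_m \ge 0$ on the footprint.

A {\it particle} $p = (m, s)$ consists of a type and an arrival time $s = s(p)$. We write $y(p)$, $\beta_p$, $\tau_p$, $w(p, q)$ for the data of the corresponding types. The arrivals up to time $t$ form a Poisson process $\omega$ on $M \times (0, t]$ with intensity $\mu := \nu \otimes \mathrm{Leb}$.

\subsection{Last passage times} A {\it chain} is a sequence of particles $p_1, \ldots, p_k$, $k \ge 0$, with strictly increasing arrival times. It is {\it attached} to $y \in \R^d$ if consecutive terms of the sequence $y(p_1), \ldots, y(p_k), y$ are at distance at most $3R$.

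\begin{lemma}[Finite speed]\label{speed}
There is a constant $\Lambda \ge 1$ such that for all $y$ and $t$, with probability at least $1 - e^{-t}$, every chain in $\omega$ attached to $y$ has at most $\Lambda t$ particles.
\end{lemma}
\begin{proof}
Let $v := \sup_y \nu\{m : |y(m) - y| \le 3R\}$ and $\Lambda := \max(e^2 v, 1)$. The expected number of attached chains with $k$ particles is at most $(vt)^k/k! \le (evt/k)^k$. For $k = \lceil \Lambda t \rceil$ this is at most $e^{-t}$. The last $k$ particles of a longer attached chain also form an attached chain.
\end{proof}

Let $\Omega_t$ be the set of locally finite configurations in $M \times (0, t]$ with only finitely many chains attached to each point. The same first moment bound, applied to rational points, shows that $\omega \in \Omega_t$ almost surely. The set $\Omega_t$ is closed under adding or removing finitely many particles. All configurations below belong to it.

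A {\it boundary pair} $\bu = (f, g)$ is a pair of profiles, given together with a point $y(\bu)$ such that $g$ is supported within distance $R$ of $y(\bu)$. For $g = \delta_x$ we take $y(\bu) = x$, and for $g = \beta_m$ we take $y(\bu) = y(m)$. The {\it weight} of a chain from $f$ to $g$ is
$$
\langle f, \beta_{p_1} \rangle + w(p_1, p_2) + \cdots + w(p_{k-1}, p_k) + \langle \tau_{p_k}, g \rangle,
$$
and the empty chain has weight $\langle f, g \rangle$. The {\it last passage time} $G(\bu; \omega)$ is the largest weight of a chain in $\omega$. Chains of finite weight are attached to $y(\bu)$, so the maximum exists. If $G(\bu; \omega) > -\infty$, a maximizing chain is called a {\it geodesic}. A geodesic with the largest number of particles is called {\it full}.

Iterating \eqref{rule}, we see that the surface grown from a profile $h_0$ is
\begin{align}\label{lpp}
h_t(x) = G((h_0, \delta_x); \omega).
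\end{align}
This is the path representation used in \cite{pen}, and it constructs the process on the infinite substrate.

We say that some particles {\it cover} a set $A \subset \R^d$ if $A \cap S$ lies in the union of their footprints.

\begin{lemma}[Covering]\label{cover}
\leavevmode
\begin{itemize}
\item[(a)] The particles arriving in a time interval of length $s$ cover a given ball of radius $L \ge 1$ with probability at least $1 - C L^d e^{-cs}$.
\item[(b)] If $\langle f, g \rangle > -\infty$ and finitely many particles cover the support of $f$ or of $g$, then one of them, say $p$, satisfies $\langle f, g \rangle \le \langle f, \beta_p \rangle + \langle \tau_p, g \rangle$.
\item[(c)] Consider a full geodesic for $(f, g)$ and a time interval $I$. Let $g'$ be the bottom profile of its first particle after $I$, or $g' = g$ if there is none. If the particles arriving in $I$ cover the support of $g'$, then the geodesic has a particle in $I$.
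\end{itemize}
\end{lemma}
\begin{proof}
(a) On the lattice it suffices that each site receives a particle. In the continuum, choose $\rho_1 > 0$ with $F((\rho_1, R]) > 0$ and split $\R^d$ into cubes of diameter $\rho_1$. It suffices that each cube meeting the ball receives a particle of radius larger than $\rho_1$.

(b) If $z$ is in the footprint of $p$, then $f(z) + g(z) \le (f(z) + \beta_p(z)) + (\tau_p(z) + g(z))$. Now take the supremum over $z$.

(c) Otherwise (b) lets us insert a particle from $I$ without lowering the weight.
\end{proof}

\section{Lifts and their cost}\label{sec:lifts}

\subsection{Definitions} Let $\gamma_0 > 0$ be a constant, to be chosen in Lemma~\ref{const}. For an ordered pair $\pi$ of distinct particles, we write $\omega + \pi$ and $\omega - \pi$ for the configurations with these two particles added or removed.

\begin{definition}
Let $G(\bu; \omega) > -\infty$. A pair $\pi$ of new particles in $M \times (0, t]$ is a {\it lift} for $\bu$ at $\omega$ if its {\it gain} $\gamma := G(\bu; \omega + \pi) - G(\bu; \omega)$ is at least $\gamma_0$, and
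\begin{align}\label{lift}
G(\bv; \omega + \pi) \le G(\bv; \omega) + \gamma \quad \text{ for every boundary pair } \bv.
\end{align}
\end{definition}

\begin{example}
In a lattice model, take two particles of a geodesic and repeat each of them at the same site an instant later. This amounts to making both particles one unit taller, so it is a lift with gain $2$. An arbitrary insertion need not be a lift, since it may connect chains which were not connected before.
\end{example}

A {\it rate} for $\bu$ is a measurable function $r(\omega, \pi) \ge 0$ which vanishes unless $\pi$ is a lift for $\bu$ at $\omega$. Its {\it outflow} and {\it inflow} are
$$
\out r(\omega) := \int r(\omega, \pi)\, \mu^{\otimes 2}(d\pi), \qquad
\inn r(\omega) := \sum_{\pi \subset \omega} r(\omega - \pi, \pi),
$$
where the sum runs over ordered pairs of distinct particles of $\omega$. They are related by the Mecke formula \cite[Thm.~4.4]{lp}: for every measurable $\Psi \ge 0$,
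\begin{align}\label{mecke}
\E \int \Psi(\omega, \pi)\, \mu^{\otimes 2}(d\pi) = \E \sum_{\pi \subset \omega} \Psi(\omega - \pi, \pi).
\end{align}

\begin{definition}
Put $B := 12d + 16$. We say that $\cL(t, \lambda)$ holds if for every boundary pair $\bu$ there are a rate $r$ for $\bu$ and an event $E \subseteq \Omega_t$ such that $\out r = 1_E$ and $\inn r \le e^{\lambda}$ everywhere on $\Omega_t$, and
$$
\Prob\left(G(\bu; \omega) > -\infty,\ \omega \notin E\right) \le t^{-B}.
$$
For the pairs $\bu = (\tau_m, \beta_{m'})$ we also require that $r$ is jointly measurable in $(m, m', \omega, \pi)$.
\end{definition}

The last requirement will hold because all our rates are given by explicit formulas.

\subsection{Properties}

\begin{lemma}[Low cost excludes concentration]\label{anti}
If $\cL(t, \lambda)$ holds, then for every boundary pair $\bu$ and every $a \in \R$ we have
$$
\Prob\left(a \le G(\bu; \omega) < a + \gamma_0\right) \le e^{\lambda} - 1 + t^{-B}.
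$$
\end{lemma}
\begin{proof}
Write $G(\omega) = G(\bu; \omega)$. A lift increases $G$ by at least $\gamma_0$, so by \eqref{mecke},
\begin{align*}
\Prob(G \ge a) - t^{-B} &\le \E\left[1_{G \ge a} \out r\right] \\
&= \E \sum_{\pi \subset \omega} r(\omega - \pi, \pi)\, 1_{G(\omega - \pi) \ge a}
\le e^{\lambda}\, \Prob(G \ge a + \gamma_0).
\end{align*}
Now subtract $\Prob(G \ge a + \gamma_0)$ from both sides.
\end{proof}

\begin{lemma}[Normalization]\label{norm}
Let $\cR$ be a rate and $E$ an event. Suppose that every $\omega \in E$ satisfies $0 < \out \cR(\omega) < \infty$ and
$$
\inn \cR(\omega + \pi) \le e^{\lambda} \out \cR(\omega) \quad \text{ whenever } \cR(\omega, \pi) > 0.
$$
Then the rate $r(\omega, \pi) := 1_E(\omega)\, \cR(\omega, \pi)/\out \cR(\omega)$ has $\out r = 1_E$ and $\inn r \le e^{\lambda}$ everywhere.
\end{lemma}
\begin{proof}
The first claim is clear. If $r(\omega' - \pi, \pi) > 0$, then $0 < \inn \cR(\omega') < \infty$ and
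$$
r(\omega' - \pi, \pi) \le e^{\lambda}\, \cR(\omega' - \pi, \pi)/\inn \cR(\omega').
$$
Summing over $\pi \subset \omega'$ gives the second claim.
\end{proof}

\section{Lifts of bounded cost}\label{sec:base}

\begin{theorem}\label{base}
There are constants $\gamma_0 > 0$ and $\lambda_0 \ge 1$ such that $\cL(t, \lambda_0)$ holds for all large $t$.
\end{theorem}

The lifts will consist of copies of particles on a geodesic. In the continuum we must allow slightly displaced copies, and one such copy may help a competitor more than it helps the geodesic. This is why we insert two: one above a particle $p$, and one below a later particle $q$.

\subsection{Stable particles} Let $\varepsilon > 0$. For a type $m$, put $U(m) := \{m\}$ on the lattice. For $m = (y, \rho)$ in the continuum, put
$$
U(m) := \{(y', \rho') \in M : |y - y'| \le \varepsilon,\ |\rho - \rho'| \le \varepsilon\}.
$$
Let $L$ be a positive integer and $n := \lfloor t/(3L) \rfloor$. The intervals $H_j := (3jL, 3(j+1)L]$, $0 \le j < n$, are called {\it layers}. Split $\R^d$ into the cubes $Q = L(\mathbf{k} + [0,1)^d)$, $\mathbf{k} \in \Z^d$, and let $Q^+$ be the set of points within distance $5R$ of $Q$. Given also $\kappa > 0$, call the cell $(Q, j)$ {\it regular} if:
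\begin{itemize}
\item[(R1)] for each of the three thirds of $H_j$, the particles arriving in that third cover $Q^+$;
\item[(R2)] every particle arriving in $Q^+$ during $H_j$ has a type $m$ with $w(m, m) \ge \gamma_0$ and $\nu(U(m)) \ge \kappa$;
\item[(R3)] any two distinct particles arriving in $Q^+$ during $H_j$ have arrival times more than $\varepsilon$ apart, and in the continuum their types satisfy $\big|\, |y - y'| - \rho - \rho' \big| > 2\varepsilon$.
\end{itemize}
This event depends only on the arrivals during $H_j$. A particle is {\it stable} if, for some regular cell $(Q, j)$, it arrives in the middle third of $H_j$ within distance $2R$ of $Q$.

Put $C_1 := 12 \sqrt{d}\, R \Lambda + d$ and $\eta := \gamma_0/7$.

\begin{lemma}[Choice of constants]\label{const}
One can choose $L, \gamma_0, \varepsilon, \kappa$ so that every cell is regular with probability at least $1 - 4^{-(2d + C_1 + 2)}$, and
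$$
\varepsilon < \min(L,\, R/2,\, \gamma_0/2), \qquad \sqrt{8 R \varepsilon} \le \eta.
$$
\end{lemma}
\begin{proof}
All cells are translates of each other. By Lemma~\ref{cover}(a), the probability of (R1) tends to $1$ as $L \to \infty$. Fix a large $L$. Almost surely, the particles arriving in $Q^+$ during $H_j$ are finite in number, have distinct arrival times, and have $w(m, m) > 0$ and $\nu(U(m)) > 0$ for every $\varepsilon$. In the continuum, almost surely no two of them have $|y - y'| = \rho + \rho'$. It remains to take $\gamma_0$, then $\varepsilon$, and then $\kappa$ small enough.
\end{proof}

We fix these constants from now on.

\begin{lemma}\label{many}
Let $\bu$ be a boundary pair and $n \ge 1$. With probability at least $1 - e^{-t} - 2^{-n}$ the following holds. Every chain attached to $y(\bu)$ has at most $\Lambda t$ particles, and every full geodesic for $\bu$ has stable particles in at least $n/2$ different layers.
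\end{lemma}
\begin{proof}
Assume the event of Lemma~\ref{speed} and take a full geodesic. Let $z_j$ be the position of its first particle after the middle third of $H_j$, or $z_j = y(\bu)$ if there is none. Put $z_n := y(\bu)$. Let $Q_j$ be the cube containing $z_j$, with index $\mathbf{k}_j$. If $(Q_j, j)$ is regular, then by (R1) and Lemma~\ref{cover}(c) the geodesic has a particle in the middle third of $H_j$. The last such particle is within distance $2R$ of $z_j$, so it is stable.

We have $\sum_j |z_j - z_{j+1}| \le 2 R \Lambda t$ and $t \le 6Ln$. Hence $\sum_j \|\mathbf{k}_j - \mathbf{k}_{j+1}\|_1 \le C_1 n$. Since $\mathbf{k}_n$ is fixed, at most $2^{dn} \cdot 2^{dn + C_1 n}$ sequences of cubes satisfy this inequality. For a fixed sequence, the $n$ cells lie in different layers and are regular independently. By Lemma~\ref{const}, at least $n/2$ of them are irregular with probability at most $2^n \cdot 2^{-(2d + C_1 + 2)n}$. Summing over the sequences gives $2^{-n}$.
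\end{proof}

\subsection{Inserting two copies} A {\it copy} of a stable particle $p = (m, s)$ is a particle $(m', s')$ with $m' \in U(m)$ and $0 < |s' - s| < \varepsilon$. It lies in the same layer as $p$, and by (R3) it does not belong to $\omega$.

For particles $a, b$, not necessarily in $\omega$, let $[a, b]$ be the largest weight of a chain from $\tau_a$ to $\beta_b$ formed by particles of $\omega$ arriving strictly between $s(a)$ and $s(b)$. We also allow $a = f$ or $b = g$, where $(f, g)$ is a boundary pair; then there is no restriction on arrival times at that end. Write $X \approx Y$ if $X = Y = -\infty$, or both are finite and $|X - Y| \le \eta$.

\begin{lemma}\label{copy}
Let $p'$ be a copy of a stable particle $p$. Let $a$ be $f$ or a particle from an earlier layer, and let $b$ be $g$ or a particle from a later layer. Then
$$
w(p, p') \approx w(p, p), \quad w(p', p) \approx w(p, p), \quad [a, p']^{\circ} \approx [a, p], \quad [p', b]^{\circ} \approx [p, b],
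$$
where the circle means that the chains may not use $p$.
\end{lemma}
\begin{proof}
Let $(Q, j)$ be a cell which makes $p$ stable. Call $o \in \omega \setminus \{p\}$ a {\it neighbour} if it arrives during $H_j$ and one of $w(o, p)$, $w(o, p')$, $w(p, o)$, $w(p', o)$ is finite. A neighbour is within distance $3R$ of $y(p)$, so its position is in $Q^+$. By (R3) it arrives before both $p$ and $p'$, or after both. We claim that
\begin{align}\label{near}
w(o, p') \approx w(o, p), \qquad w(p', o) \approx w(p, o).
\end{align}
On the lattice these are equalities. In the continuum, passing from $p$ to $p'$ changes the distance to $o$ and the sum of the radii by at most $\varepsilon$ each. So by (R3) all four weights are finite. The radicand in \eqref{balls} changes by at most $8R\varepsilon$, and hence its square root changes by at most $\eta$. This proves \eqref{near}. The same computation with $o = p$ gives the first two relations of the lemma; the weights are finite because $\varepsilon < \gamma_0/2$, which is at most the radius of $p$.

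Take a chain of finite weight from $a$ to $p'$ which avoids $p$. If it has no particle in $H_j$, then by (R1) and Lemma~\ref{cover}(b) we can append a particle from the first third of $H_j$ without lowering the weight. (That particle is a neighbour arriving before $p$, so it also arrives before $p'$.) We may therefore assume that the last particle of the chain is a neighbour. The same chain then leads from $a$ to $p$, and by \eqref{near} its weight changes by at most $\eta$. Exchanging the roles of $p$ and $p'$ gives $[a, p']^{\circ} \approx [a, p]$. The last relation follows in the same way, using the last third of $H_j$.
\end{proof}

Call $\pi = (p', q')$ a {\it doubling} for $\bu$ at $\omega$ if some geodesic for $\bu$ contains stable particles $p$ and $q$, with $p$ in an earlier layer than $q$, such that $p'$ is a copy of $p$ arriving after $p$, and $q'$ is a copy of $q$ arriving before $q$.

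\begin{lemma}\label{double}
Let $\pi = (p', q')$ be a doubling for $\bu$ at $\omega$. Then:
\begin{itemize}
\item[(a)] $\pi$ is a lift for $\bu$ at $\omega$;
\item[(b)] every geodesic for $\bu$ in $\omega + \pi$ contains both $p'$ and $q'$;
\item[(c)] some geodesic for $\bu$ in $\omega + \pi$ becomes a chain attached to $y(\bu)$ when $p'$ and $q'$ are deleted.
\end{itemize}
\end{lemma}
\begin{proof}
Put $w_p := w(p, p)$ and $w_q := w(q, q)$. Both are at least $\gamma_0 = 7\eta$ by (R2). The number $[p, q]$ is finite, since $p$ and $q$ lie on a geodesic. By Lemma~\ref{copy} we have $[p', q'] \approx [p, q'] \approx [p, q]$. Hence
$$
\gamma := w(p, p') + [p', q'] + w(q', q) - [p, q]
$$
satisfies
\begin{align}\label{gain}
\gamma \ge w_p + w_q - 4\eta \ge \max(w_p, w_q) + 3\eta.
\end{align}

Let $\bv = (f, g)$ be any boundary pair and $G := G(\bv; \omega)$. By (R3), a chain of finite weight has no particle between $p$ and $p'$. Since $w(p, p') > \eta$, Lemma~\ref{copy} gives
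$$
[f, p'] = \max\left([f, p']^{\circ},\ [f, p] + w(p, p')\right) = [f, p] + w(p, p').
$$
Likewise $[q', g] = w(q', q) + [q, g]$. Now sort the chains in $\omega + \pi$ by the new particles they use. Those using neither have weight at most $G$. Those using only $p'$ have weight at most
$$
[f, p'] + [p', g] \le [f, p] + [p, g] + w_p + 2\eta \le G + w_p + 2\eta.
$$
Similarly, those using only $q'$ have weight at most $G + w_q + 2\eta$. The largest weight of a chain using both is
\begin{align}\label{both}
[f, p'] + [p', q'] + [q', g] = [f, p] + [p, q] + [q, g] + \gamma \le G + \gamma,
\end{align}
with equality for $\bv = \bu$. Together with \eqref{gain}, this proves (a) and (b).

For $\bv = \bu$, the value \eqref{both} is attained by a chain in which $p'$ directly follows $p$, and $q$ directly follows $q'$. After deleting $p'$ and $q'$, consecutive positions are at distance at most $2R + 2\varepsilon \le 3R$. This proves (c).
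\end{proof}

\begin{proof}[Proof of Theorem~\ref{base}]
Let $\cR(\omega, \pi)$ be the indicator that $\pi$ is a doubling for $\bu$ at $\omega$. It is a rate by Lemma~\ref{double}(a). Let $E$ be the intersection of $\{G(\bu; \omega) > -\infty\}$ with the event of Lemma~\ref{many}, and let $\omega \in E$.

The outflow at $\omega$ is finite, because there are finitely many geodesics. By (R2), the copies of a stable particle arriving after it have $\mu$-measure at least $\kappa\varepsilon$, and so do those arriving before it. Hence, for large $t$,
$$
\out \cR(\omega) \ge \binom{\lceil n/2 \rceil}{2} (\kappa \varepsilon)^2 \ge c\, t^2.
$$
Let $\pi$ be a doubling. By Lemma~\ref{double}(c), the configuration $\omega + \pi$ has a geodesic with at most $\Lambda t + 2$ particles. By Lemma~\ref{double}(b), every pair contributing to $\inn \cR(\omega + \pi)$ lies on this geodesic. Thus $\inn \cR(\omega + \pi) \le (\Lambda t + 2)^2$, and Lemma~\ref{norm} applies with a constant $\lambda_0 \ge 1$. Finally, $e^{-t} + 2^{-n} \le t^{-B}$ for large $t$.
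\end{proof}

\section{Reducing the cost}\label{sec:step}

\begin{theorem}\label{step}
There is a constant $\ell_*$ such that for $\ell \ge \ell_*$ and $1/\log \ell \le \lambda \le \lambda_0$ we have
$$
\cL(\ell, \lambda) \implies \cL\left(\ell^2, (1 - \alpha)\lambda\right).
$$
\end{theorem}

Throughout this section we assume $\cL(\ell, \lambda)$ with $1/\log \ell \le \lambda \le \lambda_0$. Note that $2\alpha = 1/(2B + 1)$. Put
$$
a := e^{\lambda}, \qquad b := e^{(1 - 2\alpha)\lambda}, \qquad N := \left\lceil \frac{B \log \ell}{\log b} \right\rceil.
$$
Then
\begin{align}\label{par}
a/b = b^{1/(2B)}, \qquad b^{N-1} \le \ell^B \le b^N, \qquad N \le 2B (\log \ell)^2 + 1.
\end{align}
We first reweight a rate so that its inflow is usually at most $b$ times its outflow. The new outflow is far from constant. We then add such rates over many time intervals, so that one lift hardly affects the total, and normalize.

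\subsection{Reweighting}

\begin{lemma}\label{tilt}
For every boundary pair $\bv$ there are a rate $\tilde r_{\bv}$ for $\bv$ on $\Omega_\ell$ and an event $\mathrm{Bad}(\bv)$ of probability at most $2\ell^{-B}$ such that:
\begin{itemize}
\item[(a)] $\out \tilde r_{\bv} \le N \sqrt{\ell}$ and $\inn \tilde r_{\bv} \le a N \sqrt{\ell}$ everywhere;
\item[(b)] if $G(\bv; \omega) > -\infty$ and $\omega \notin \mathrm{Bad}(\bv)$, then
$$
\out \tilde r_{\bv}(\omega) \ge 1 \quad \text{ and } \quad \inn \tilde r_{\bv}(\omega) \le b \out \tilde r_{\bv}(\omega).
$$
\end{itemize}
\end{lemma}
\begin{proof}
Let $r$ and $E$ be given by $\cL(\ell, \lambda)$. Define a positive linear operator by
$$
T\psi(\omega) := \sum_{\pi \subset \omega} r(\omega - \pi, \pi)\, \psi(\omega - \pi).
$$
Since $T1 = \inn r \le a$, we have $T^j 1 \le a^j$. By \eqref{mecke}, we have $\E\, T\psi = \E[\psi \out r] \le \E\, \psi$ for $\psi \ge 0$, and so $\E\, T^j 1 \le 1$. Put
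$$
\varphi := \sum_{j = 0}^{N-1} b^{-j}\, T^j 1, \qquad \tilde r_{\bv}(\omega, \pi) := \varphi(\omega)\, r(\omega, \pi).
$$
By \eqref{par}, we have $1 \le \varphi \le N (a/b)^{N-1} \le N \sqrt{\ell}$. Moreover,
\begin{align}\label{flows}
\out \tilde r_{\bv} = \varphi\, 1_E, \qquad \inn \tilde r_{\bv} = T\varphi = b \left(\varphi - 1 + b^{-N}\, T^N 1\right).
\end{align}
Since $T\varphi \le a \sup \varphi$, we get (a). Now let
$$
\mathrm{Bad}(\bv) := \{G(\bv; \omega) > -\infty,\ \omega \notin E\} \cup \{T^N 1 > b^N\}.
$$
By Markov's inequality its probability is at most $\ell^{-B} + b^{-N} \le 2\ell^{-B}$, and (b) follows from \eqref{flows}.
\end{proof}

\subsection{Skeletons} Let $t := \ell^2$ and $K := \lfloor (\ell - 1)/2 \rfloor$. Split $(0, t]$ into consecutive intervals
$$
J_0,\ I_1,\ J_1,\ \ldots,\ I_K,\ J_K,
$$
all of length $\ell$ except the last, whose length is between $\ell$ and $3\ell$. Let $\omega_i$ be the part of $\omega$ arriving in $I_i$. After a time shift we view it as an element of $\Omega_\ell$. Particles will be inserted only in the intervals $I_i$.

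Fix a boundary pair $\bu$. Let $\xi_i$ be the finite set of particles arriving in $J_i$ within distance $3R\Lambda t$ of $y(\bu)$, and let $\xi := \xi_0 \cup \cdots \cup \xi_K$. Note that $\xi, \omega_1, \ldots, \omega_K$ are independent.

A {\it skeleton} is a chain $\sigma$ in $\xi$ which meets every $\xi_i$. For $1 \le i \le K$ put $\bv_i(\sigma) := (\tau_p, \beta_q)$, where $p$ is the last particle of $\sigma$ in $\xi_{i-1}$ and $q$ is its first particle in $\xi_i$. Consider the chains in $\omega$ whose part outside $I_1 \cup \cdots \cup I_K$ is exactly $\sigma$. Their largest weight, for the pair $\bu$, is
\begin{align}\label{value}
V(\sigma; \omega) = V_0(\sigma) + \sum_{i = 1}^{K} G(\bv_i(\sigma); \omega_i),
\end{align}
where $V_0(\sigma)$ does not depend on $\omega_1, \ldots, \omega_K$. Let $A$ be the event that
$$
\max_{\sigma} V(\sigma; \omega) = G(\bu; \omega) > -\infty.
$$
Order the skeletons lexicographically; this order depends only on $\xi$. For $\omega \in A$, let $\sigma(\omega)$ be the first skeleton attaining the maximum.

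Define
$$
\cR(\omega, \pi) := \tilde r_{\bv_i(\sigma(\omega))}(\omega_i, \pi) \quad \text{ if $\omega \in A$ and both particles of $\pi$ arrive in $I_i$,}
$$
and $\cR(\omega, \pi) := 0$ in all other cases.

\begin{lemma}[Lifts preserve the skeleton]\label{skel}
If $\cR(\omega, \pi) > 0$, then $\pi$ is a lift for $\bu$ at $\omega$, we have $\omega + \pi \in A$, and $\sigma(\omega + \pi) = \sigma(\omega)$. Consequently, $\cR$ is a rate for $\bu$, and for $\omega \in A$ with $\sigma = \sigma(\omega)$ we have
\begin{align}\label{sums}
\out \cR(\omega) = \sum_{i = 1}^{K} \out \tilde r_{\bv_i(\sigma)}(\omega_i), \qquad
\inn \cR(\omega) \le \sum_{i = 1}^{K} \inn \tilde r_{\bv_i(\sigma)}(\omega_i).
\end{align}
\end{lemma}
\begin{proof}
Suppose $\pi$ arrives in $I_i$. It is a lift for $\bv_i(\sigma(\omega))$ at $\omega_i$, with some gain $\gamma \ge \gamma_0$. Take any boundary pair $\bv = (f, g)$ and any chain in $\omega + \pi$. Let $f'$ be the top profile of its last particle before $I_i$, or $f$ if there is none. Let $g'$ be the bottom profile of its first particle after $I_i$, or $g$ if there is none. By \eqref{lift} for the pair $(f', g')$, we can replace the part of the chain in $I_i$ by a chain in $\omega_i$, losing at most $\gamma$. Therefore
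$$
G(\bv; \omega + \pi) \le G(\bv; \omega) + \gamma.
$$

Adding $\pi$ does not change $\xi$. By \eqref{value} and \eqref{lift}, the value of every skeleton increases by at most $\gamma$, while the value of $\sigma(\omega)$ increases by exactly $\gamma$. So $G(\bu; \cdot)$ increases by exactly $\gamma$, the pair $\pi$ is a lift, and $\omega + \pi \in A$. The skeletons preceding $\sigma(\omega)$ had strictly smaller values than $\sigma(\omega)$, and they still do. Hence $\sigma(\omega + \pi) = \sigma(\omega)$.

The first formula in \eqref{sums} holds by definition. For the second, note that each nonzero term $\cR(\omega - \pi, \pi)$ has $\sigma(\omega - \pi) = \sigma$. So it equals $\tilde r_{\bv_i(\sigma)}(\omega_i - \pi, \pi)$, where $I_i$ is the interval containing $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{step}]
Call an index $1 \le i \le K$ {\it bad} if $\omega_i \in \mathrm{Bad}((\tau_p, \beta_q))$ for some $p \in \xi_{i-1}$ and $q \in \xi_i$. Let $E$ be the event that $A$ holds and at most two indices are bad. We apply Lemma~\ref{norm} to $\cR$ and $E$.

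We first estimate the probability. Suppose that the event of Lemma~\ref{speed} holds for $y(\bu)$, and that for each $i$ the particles arriving in $J_i$ cover the ball of radius $3R\Lambda t + R$ around $y(\bu)$. If $G(\bu; \omega) > -\infty$, then a full geodesic stays within distance $3R\Lambda t$ of $y(\bu)$, and it meets every $J_i$ by Lemma~\ref{cover}(c). So $A$ holds, and Lemma~\ref{cover}(a) gives
$$
\Prob\left(G(\bu; \omega) > -\infty,\ \omega \notin A\right) \le e^{-t} + C \ell^{2d + 1} e^{-c\ell}.
$$
The size of each $\xi_i$ is a Poisson variable with mean at most $C \ell^{2d+1}$. For large $\ell$, all these sizes are at most $\ell^{2d+2}$ with probability at least $1 - e^{-\ell}$. Condition on such a $\xi$. The indices are then bad independently, each with probability at most $2\ell^{4d + 4 - B}$. Since $2K \le \ell$, the probability that at least three are bad is at most
$$
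\left(\ell^{4d + 5 - B}\right)^3 = \ell^{-2B - 1}.
$$
Altogether, $\Prob(G(\bu; \omega) > -\infty,\ \omega \notin E) \le \ell^{-2B} = t^{-B}$ for large $\ell$.

Now let $\omega \in E$ and $\sigma = \sigma(\omega)$. All terms in \eqref{value} are finite, so Lemma~\ref{tilt}(b) applies to $\bv_i(\sigma)$ and $\omega_i$ whenever $i$ is not bad. In particular,
$$
K - 2 \le \out \cR(\omega) < \infty.
$$
Let $\cR(\omega, \pi) > 0$, with $\pi$ arriving in $I_j$. By Lemma~\ref{skel}, the configuration $\omega + \pi$ lies in $A$ and has the same skeleton $\sigma$. It also has the same parts $\omega_i$ for $i \ne j$. Apply \eqref{sums} to $\omega + \pi$. We use Lemma~\ref{tilt}(a) for the index $j$ and for the bad indices of $\omega$, and Lemma~\ref{tilt}(b) for all other indices. This gives
$$
\inn \cR(\omega + \pi) \le b \out \cR(\omega) + 3 a N \sqrt{\ell} \le \left(b + \frac{3 a N \sqrt{\ell}}{K - 2}\right) \out \cR(\omega).
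$$
By \eqref{par} and $a \le e^{\lambda_0}$, the last fraction is at most $C \ell^{-1/2} (\log \ell)^2$. For large $\ell$ this is at most $\alpha/\log \ell \le \alpha\lambda$. Since $b \ge 1$, we have
$$
b + \alpha\lambda \le b\, e^{\alpha\lambda} = e^{(1 - \alpha)\lambda}.
$$
Lemma~\ref{norm} now gives the required rate. The lower bounds on $\ell$ used above depend neither on $\bu$ nor on $\lambda$.
\end{proof}

\begin{remark}
The optimal skeleton depends on $\omega_i$, and it may well select a boundary pair for which $\omega_i$ is atypical. The proof makes no attempt to describe this bias. It is enough that there are only polynomially many pairs to select from.
\end{remark}

\section{Roughness}\label{sec:rough}

\subsection{Main estimates}

\begin{theorem}\label{time}
For every boundary pair $\bu$, all $t \ge 2$ and all $a \in \R$, the last passage time over $(0, t]$ satisfies
$$
\Prob\left(a \le G(\bu; \omega) \le a + 1\right) \le C (\log t)^{-\alpha}.
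$$
In particular, this bound holds for $h_t(x)$, for every initial profile $h_0$ and every $x \in S$.
\end{theorem}
\begin{proof}
Enlarge $\ell_*$ so that $\ell_* \ge 3$ and Theorem~\ref{base} applies at all times from $\ell_*$ on. We may assume $t \ge \ell_*$. Write $t = \ell^{2^k}$ with an integer $k \ge 0$ and $\ell_* \le \ell < \ell_*^2$. Start from $\cL(\ell, \lambda_0)$ and apply Theorem~\ref{step} $k$ times. The lower bound on the cost in its hypothesis is preserved, since each step doubles the logarithm of the time and $1 - \alpha \ge 1/2$. We obtain $\cL(t, \lambda)$ with
$$
\lambda = (1 - \alpha)^k \lambda_0 \le 2^{-\alpha k} \lambda_0 \le \lambda_0 \left(\frac{2 \log \ell_*}{\log t}\right)^{\alpha}.
$$
Cover $[a, a + 1]$ by $\lceil 1/\gamma_0 \rceil + 1$ half-open intervals of length $\gamma_0$, and apply Lemma~\ref{anti} together with $e^{\lambda} - 1 \le e^{\lambda_0} \lambda$. The statement about $h_t(x)$ follows from \eqref{lpp}.
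\end{proof}

\begin{theorem}\label{space}
For every real-valued initial profile, all $t \ge 2$, all $x, y \in S$ with $|x - y| \ge 2$ and all $a \in \R$, we have
$$
\Prob\left(a \le h_t(x) - h_t(y) \le a + 1\right) \le C \left(\log \min(t, |x - y|)\right)^{-\alpha}.
$$
\end{theorem}
\begin{proof}
Put $s := \min(t, |x - y|/(7R\Lambda))$. By enlarging $C$ we may assume $s \ge 2$. Condition on the arrivals up to time $t - s$, and let $f := h_{t-s}$, which is a real-valued profile. Then $h_t(x)$ and $h_t(y)$ are the last passage times for $(f, \delta_x)$ and $(f, \delta_y)$ over $(t - s, t]$.

Let $X$ and $Y$ be these last passage times computed only from the particles within distance $3R\Lambda s$ of $x$ and of $y$, respectively. They are finite and independent. By Lemma~\ref{speed}, each of the events $X \ne h_t(x)$ and $Y \ne h_t(y)$ has probability at most $e^{-s}$. So by Theorem~\ref{time}, the variable $X$ lies in any given unit interval with probability at most $C (\log s)^{-\alpha} + e^{-s}$. By independence the same is true of $X - Y$. The probability in the statement is therefore at most $C (\log s)^{-\alpha} + 3e^{-s}$, which gives the result.
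\end{proof}

\subsection{Width and stationary surfaces} We use the following observation. If a random variable $X$ lies in every closed unit interval with probability at most $p \le 1/4$, then $\Prob(|X| \le 1/(8p)) \le 1/2$, and hence
\begin{align}\label{moment}
\E X^2 \ge \frac{1}{128\, p^2}.
\end{align}

\begin{corollary}[Divergence of the width]\label{width}
Let $h_0 = 0$ and $W(t)^2 := \Var h_t(0)$. In every dimension, for the lattice and the continuum models, we have $W(t) \ge c (\log t)^{\alpha}$ for all large $t$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{time} and \eqref{moment} to $h_t(0) - \E h_t(0)$.
\end{proof}

\begin{remark}
For $d = 1$ this is weaker than the bound $W(t)^2 \ge c \log t$ in \cite{pen}. On the lattice, that bound assumes that the support of $D$ is an interval.
\end{remark}

\begin{corollary}[Stationary surfaces]\label{stat}
In a lattice model, let $h$ be a random real-valued surface with $h(0) = 0$ whose law is invariant for the process $h_t - h_t(0)$. Then for $|x| \ge 2$ we have
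$$
\sup_{a \in \R}\, \Prob\left(a \le h(x) \le a + 1\right) \le C (\log |x|)^{-\alpha}.
$$
\end{corollary}
\begin{proof}
Start the process from $h$, condition on $h$, and apply Theorem~\ref{space} with $y = 0$ and $t = |x|$.
\end{proof}

\begin{corollary}[Finite substrates]\label{torus}
Run a lattice model on the torus $(\Z/n\Z)^d$ from any real-valued surface, and let $W_{t,n}^2$ be the sample variance of the $n^d$ heights at time $t$. If $\min(t, n)$ is large, then
$$
\E\, W_{t,n}^2 \ge c \left(\log \min(t, n)\right)^{2\alpha}.
$$
\end{corollary}
\begin{proof}
We have $W_{t,n}^2 = \frac{1}{2} n^{-2d} \sum_{x, y} (h_t(x) - h_t(y))^2$, and at least a third of the pairs $x, y$ are at distance at least $n/4$. For such a pair, repeat the proof of Theorem~\ref{space} with $s = \min(t, n/(50R\Lambda))$. Lemma~\ref{speed} holds on the torus with the same proof. The balls of radius $3R\Lambda s + R$ around $x$ and $y$ are disjoint and do not wrap around the torus. So $X$ and $Y$ are independent, and each has the same law as on $\Z^d$ with the periodic extension of $f$. Hence $h_t(x) - h_t(y)$ lies in any unit interval with probability at most $C (\log s)^{-\alpha}$, and \eqref{moment} applies.
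\end{proof}

\section{Concluding remarks and open questions}\label{sec:final}

\subsection{The growth exponent} The expected behaviour of $W(t)$ is a power of $t$, while our lower bound is a small power of $\log t$. The loss comes from the union bound over boundary pairs in Theorem~\ref{step}, which forces us to square the time in order to reduce the cost by a fixed factor. Many of these pairs should share most of their geodesic. Can one use this to obtain the same reduction between the times $\ell$ and $C\ell$? This would give $W(t) \ge t^{c}$.

\subsection{Other particle shapes} The shape of the particles enters only through Lemmas~\ref{speed} and~\ref{cover} and Theorem~\ref{base}. Which other off-lattice shapes, for example randomly rotated convex bodies, admit lifts of bounded cost?

\subsection{Convergence} Corollary~\ref{stat} holds for every stationary law and does not address their uniqueness. For $d \ge 2$, does the surface $h_t - h_t(0)$ grown from a flat substrate converge in distribution?

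\end{document}
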